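\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem,mathtools}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\mdim}{mdim}
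\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\Spoke}{Spoke}

\title[A Generator Theorem for Mean Dimension]
{A Generator Theorem for Mean Dimension of Open Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly when a minimal dynamical system embeds in the full shift
over a compact alphabet of dimension $d\geq1$. This happens if and only if
every finite open cover has mean dimension less than $d$. A single alphabet,
the $d$-th power of a dendrite, serves for all such systems, and a generic map
into it gives an embedding. Thus the factor $1/2$ in the embedding theorems for
cubical shifts can be removed by changing the alphabet, and mean dimension
satisfies an exact analogue of Krieger's generator theorem. We also
characterize the condition by the growth of entropy at small scales. The
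embedding criterion extends to all homeomorphisms, in terms of Meyerovitch's
dynamical dimension, and to amenable group actions with the uniform Rokhlin
property and comparison. The same method gives a dynamical version of
Kolmogorov's superposition theorem. The proof nests Kolmogorov-Ostrand families
along the past of an orbit and sends their members to endpoints of the
dendrite.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Mean dimension, defined by Gromov~\cite{Gro99} and developed by Lindenstrauss
and Weiss~\cite{LW00}, counts the real parameters per unit of time needed to
describe an orbit. It is modeled on entropy, which by Krieger's generator
theorem~\cite{Kri70} governs the size of the alphabet needed to code an ergodic
system. In this paper we prove the corresponding theorem for mean dimension.
The exact answer is given by the mean dimensions of individual open covers.

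By a \emph{system} $(X,T)$ we mean a homeomorphism $T$ of a nonempty compact
metrizable space $X$. Covers are always finite and maps are always continuous.
For families of sets, $\cV\succ\cU$ means that each member of $\cV$ lies in a
member of $\cU$. We denote the join of two covers by $\cU\vee\cV$ and put
$\cU_a^b=\bigvee_{n=a}^bT^{-n}\cU$. For open covers let
\[
\ord(\cV,x)=\#\{V\in\cV:x\in V\}-1,
\qquad
\cD(\cU)=\min_{\cV\succ\cU}\ \max_{x\in X}\ \ord(\cV,x).
\]
The mean dimensions of the cover $\cU$ and of the system are
\begin{align*}
\mdim(X,T,\cU)&=\lim_{n\to\infty}\frac{\cD(\cU_0^{n-1})}{n},\\
\mdim(X,T)&=\sup_{\cU}\mdim(X,T,\cU).
\end{align*}
A map on $X$ is \emph{$\cU$-compatible} if each of its fibers lies in a member
of $\cU$. Given a compatible metric $\rho$, let
$\rho_n(x,y)=\max_{0\leq t<n}\rho(T^tx,T^ty)$, and let $\#(\rho_n,\eps)$ be the
least size of a cover of $X$ by open sets of $\rho_n$-diameter less than
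$\eps$. The entropy at scale $\eps$ is
\[
S(X,T,\rho,\eps)=\lim_{n\to\infty}\frac{\log\#(\rho_n,\eps)}{n}
=\inf_{n\geq1}\frac{\log\#(\rho_n,\eps)}{n}.
\]

Let $K$ be a compact metrizable space, which we think of as an alphabet. The
equivariant maps from $X$ to the full shift $K^\Z$ are the maps
\[
I_f(x)=\bigl(f(T^nx)\bigr)_{n\in\Z},\qquad f\in C(X,K).
\]
We call $f$ a \emph{generator} if $I_f$ is injective, so that $I_f$ embeds
$(X,T)$ in $K^\Z$. The existence of a generator forces
$\mdim(X,T)\leq\dim K$~\cite{LW00}.

The converse has been studied for the cube $K=[0,1]^d$.
Lindenstrauss~\cite{Lin99} proved that a minimal system has a generator with
values in $[0,1]^d$ if $\mdim(X,T)<d/36$. Gutman and Tsukamoto~\cite{GT20}
improved the bound to $d/2$, which is optimal by an example of Lindenstrauss
and Tsukamoto~\cite{LT14}. Versions for other groups, with the same constant,
are proved in~\cite{GQT19,Nar24,GuL26}. Thus the necessary condition and the
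sufficient condition differ by a factor of two, and for cubes this gap cannot
be closed.

The numbers $\mdim(X,T,\cU)$ have recently been studied in their own right, by
Garc\'ia-Ramos and Gutman~\cite{GG24} and by Barak and
Lindenstrauss~\cite{BL26}. Barak~\cite{Bar26} bounded them in terms of the
entropy of $\cU$. We show that these numbers decide the embedding problem
completely once the cube is replaced by a suitable alphabet of the same
dimension.

A \emph{dendrite} is a nondegenerate locally connected metrizable continuum
containing no circle. An \emph{endpoint} is a point which is not interior to
any arc. Dendrites are one-dimensional and embed in the
plane~\cite[Chapter~X]{Nad92}. Throughout the paper, $\Lambda$ is a fixed
dendrite whose endpoints are dense, for instance Wa\.zewski's universal
dendrite. Our main result is the following.

\begin{Theorem}\label{thm:main}
Let $(X,T)$ be a minimal system and let $d\geq1$ be an integer. The following
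are equivalent:
\begin{enumerate}
\item $\mdim(X,T,\cU)<d$ for every open cover $\cU$ of $X$;
\item $(X,T)$ has a generator with values in some compact metrizable space of
dimension at most $d$;
\item the generators form a dense $G_\delta$ subset of $C(X,\Lambda^d)$;
\item there is a compatible metric $\rho$ on $X$ such that
\[
\liminf_{\eps\to0}\bigl(S(X,T,\rho,\eps)-d\log(1/\eps)\bigr)=-\infty.
\]
\end{enumerate}
\end{Theorem}

In particular the shift on $(\Lambda^d)^\Z$, which has mean dimension $d$,
contains every minimal system of mean dimension less than $d$. Let $\gen(X,T)$
be the least dimension of an alphabet in which $(X,T)$ has a generator.

\begin{Corollary}\label{cor:gen}
Let $(X,T)$ be minimal, with $\dim X>0$ and $m=\mdim(X,T)<\infty$. If $m$ is an
integer and no open cover has mean dimension $m$, then $\gen(X,T)=m$. Otherwise
$\gen(X,T)=\lfloor m\rfloor+1$. Moreover,
\[
\mdim(X,T)=\lim_{k\to\infty}\frac{\gen(X,T^k)}{k}.
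\]
\end{Corollary}

Both alternatives occur for $m=1$ (Remark~\ref{rem:critical}), so
condition~(1) of Theorem~\ref{thm:main} cannot be expressed through
$\mdim(X,T)$ alone.

There is also a version for a single cover. Let $H_a$ be the union of $a$
segments with a common end. The shift on $H_a^\Z$ is the hub-and-spoke system
$\Spoke(\{1,\ldots,a\}^\Z)$ of~\cite{BL26}.

\begin{Corollary}\label{cor:spoke}
Let $(X,T)$ be minimal, let $\cU$ be an open cover of $X$, and let $d\geq1$.
Then $\mdim(X,T,\cU)<d$ if and only if, for some $a$, there is a
$\cU$-compatible equivariant map from $X$ to $(H_a^d)^\Z$.
\end{Corollary}

Without minimality, mean dimension no longer controls embeddings, even for free
systems~\cite{DL25}. Meyerovitch introduced an invariant which repairs this.

\begin{Definition}[Meyerovitch~\cite{Mey26}]
The \emph{dynamical dimension} of an open cover $\cU$ is
\[
\Ddim(X,T,\cU)=\inf_{\cV\succ\cU}\ \sup_\mu\int\ord(\cV,x)\,d\mu(x),
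\]
where $\cV$ ranges over open covers and $\mu$ over invariant probability
measures. We put $\Ddim(X,T)=\sup_\cU\Ddim(X,T,\cU)$.
\end{Definition}

For minimal systems the two dimensions agree on every cover
(Section~\ref{sec:minimal}). Shi~\cite{Shi26} proved that a generic map
$X\to[0,1]^d$ is a generator whenever $\Ddim(X,T)<d/2$. For dendrites we obtain
a necessary and sufficient condition.

\begin{Theorem}\label{thm:all}
Let $(X,T)$ be any system and let $d\geq1$. The generators form a dense
$G_\delta$ subset of $C(X,\Lambda^d)$ if and only if $\Ddim(X,T,\cU)<d$ for
every open cover $\cU$ of $X$.
\end{Theorem}

If $f$ is a generator, then every continuous function on $X$ is a continuous
function of the infinitely many variables $f_i(T^nx)$. The next theorem says
that it can be taken to be a sum of functions of one variable.

\begin{Theorem}\label{thm:superposition}
Let $(K,c)$ be either $(\Lambda,1)$ or $([0,1],2)$. Let $(X,T)$ be a system
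with $\delta=\Ddim(X,T)<d/c$. Then a generic
$f=(f_1,\ldots,f_d)\in C(X,K^d)$ has the following property. For every
$\phi\in C(X,\R)$ and every $A>d/(d-c\delta)$ there are $g_{n,i}\in C(K,\R)$
with
\[
\phi(x)=\sum_{n=0}^\infty\sum_{i=1}^dg_{n,i}\bigl(f_i(T^nx)\bigr),
\qquad
\sum_{n,i}\|g_{n,i}\|_\infty\leq A\|\phi\|_\infty.
\]
\end{Theorem}

For $K=[0,1]$ this strengthens the embedding theorems of~\cite{GT20}
and~\cite{Shi26}, and the proof does not use them.

The equivalence of (1), (2) and (3) in Theorem~\ref{thm:main} also holds for
minimal actions of amenable groups with the uniform Rokhlin property and
comparison, and in particular for free minimal actions of $\Z^k$; see
Section~\ref{sec:amenable}.

When $T$ is the identity, Theorems~\ref{thm:all} and~\ref{thm:superposition}
reduce to classical dimension theory. Embeddings of compacta of dimension less
than $d$ in products of $d$ dendrites are due to Bowers~\cite{Bow85} and
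Sternfeld~\cite{Ste93}, and the use of endpoints comes from this work. The
superposition theorem is due to Kolmogorov~\cite{Kol57} and
Ostrand~\cite{Ost65}, and its Baire category form appears in
Kahane~\cite{Kah75}. Kolmogorov-Ostrand families were applied to dynamical
embedding problems by Levin~\cite{Lev23} and by Meyerovitch~\cite{Mey26}.
Condition~(4) of Theorem~\ref{thm:main} is a dynamical form of Szpilrajn's
description of dimension by vanishing Hausdorff measure~\cite{Szp37}.

The proof of Theorem~\ref{thm:all} splits one open cover into many families of
disjoint closed sets, each of which attaches a label to most points of $X$. The
value $f_i(T^nx)$ records the labels of $T^nx,T^{n-1}x,T^{n-2}x,\ldots$, in
this order, up to the first one that is undefined. Because of this order, the
passage of information from time $0$ to the times $0,\ldots,N-1$ can be
obstructed only by the orbit during these same times. A direct count shows that
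there are fewer than $dN$ obstructions, so one of the $dN$ coordinates carries
the label of $x$.

Informally, a coordinate carries a label by sitting at the tip of a branch, and
no other value can be mistaken for it. In an interval, a label can be confused
with a value in transit between two other labels. To compare two points one
then needs a coordinate which is unobstructed for both, and this is the source
of the factor two. We do not know whether Theorem~\ref{thm:all} holds for all
actions of $\Z^2$.

\section{A separation lemma for dendrites}\label{sec:dendrites}

By a theorem of Bing~\cite{Bin49}, $\Lambda$ carries a compatible geodesic
metric, and we fix one. Since arcs in $\Lambda$ are determined by their ends,
$\Lambda$ is then a compact $\R$-tree. In particular balls are convex, and the
point $[a,b]_t$ which divides the segment from $a$ to $b$ in the ratio
$t:(1-t)$ depends continuously on $(a,b,t)$. In this section and the next, $K$
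is either $\Lambda$ or $[0,1]$, and distances between maps are uniform
distances.

A \emph{disjoint family} is a finite family of pairwise disjoint nonempty
closed subsets of $X$. It \emph{misses} a point $x$ if none of its members
contains $x$.

\begin{Lemma}\label{lem:one-level}
Let $f^0\in C(X,K)$, and let $\cE$ be a disjoint family with
$\diam f^0(E)<\eps$ for all $E\in\cE$. Let $O_E\supseteq E$ be open sets. Then
there is $f\in C(X,K)$, at distance less than $\eps$ from $f^0$, which is
constant on each member of $\cE$, with distinct values on distinct members. If
$K=\Lambda$, we may also require that
\[
f(E)\cap f(X\setminus O_E)=\varnothing\qquad(E\in\cE).
\]
\end{Lemma}

\begin{proof}
Fix $o\in K$ and put $f^1(x)=[f^0(x),o]_\eta$, where $0<\eta<1$ is so small
that $f^1$ is at distance less than $\eps$ from $f^0$. Choose distinct points
$e_E\neq o$ such that $f^0(E)$ lies in the open ball $B(e_E,\eps)$. If
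$K=\Lambda$, choose them to be endpoints; this is possible because the
endpoints are dense. Take functions $\lambda_E\colon X\to[0,1]$ with pairwise
disjoint supports, such that $\lambda_E=1$ on $E$ and the support of
$\lambda_E$ lies in $O_E\cap(f^0)^{-1}B(e_E,\eps)$. Define
\[
f(x)=[f^1(x),e_E]_{\lambda_E(x)}
\]
on the support of $\lambda_E$, and $f=f^1$ elsewhere. Then $f$ is continuous
and $f(E)=\{e_E\}$. By convexity of balls, $f(x)\in B(f^0(x),\eps)$ for every
$x$.

Let $K=\Lambda$. Unless $\lambda_E(x)=1$ for some $E$, the point $f(x)$ is
either $o$ or an interior point of an arc. Since the points $e_E$ are distinct
endpoints other than $o$, the equality $f(x)=e_E$ forces $\lambda_E(x)=1$, and
hence $x\in O_E$.
\end{proof}

\begin{Lemma}\label{lem:nested}
Let $f^0\in C(X,K)$, and let $\cE_{N-1}\succ\cdots\succ\cE_1\succ\cE_0$ be
disjoint families with $\diam f^0(E)<\eps$ for all $E\in\cE_0$. For
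$E\in\cE_n$ let $O_{n,E}\supseteq E$ be open. Then there is $f\in C(X,K)$, at
distance less than $\eps$ from $f^0$, such that for every $0\leq n<N$:
\begin{enumerate}
\item distinct members of $\cE_n$ have disjoint images under $f$;
\item if $K=\Lambda$, then $f(E)\cap f(X\setminus O_{n,E})=\varnothing$ for
every $E\in\cE_n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{lem:one-level} to $\cE_0,\cE_1,\ldots$ in turn. After the step
for $\cE_n$, the map satisfies (1) and (2) at level $n$ and is constant on the
members of $\cE_n$. It is therefore constant on the members of $\cE_{n+1}$, so
the next step can be made with an arbitrarily small change. Conditions (1)
and~(2) say that certain pairs of compact sets have disjoint images. Hence a
small enough change preserves them at all earlier levels, and keeps the
distance from $f^0$ below $\eps$.
\end{proof}

\section{The main construction}\label{sec:construction}

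\subsection{Splitting and joining covers}

Part~(2) of the next lemma is the Kolmogorov-Ostrand construction, in the
pointwise form given in~\cite{Mey26}. We include a proof, which also gives
part~(1).

\begin{Lemma}\label{lem:split}
Let $\cV$ be an open cover of $X$ and let $S$ be a nonempty finite set.
\begin{enumerate}
\item There are open covers $\cV_s\succ\cV$, $s\in S$, such that
\[
\sum_{s\in S}\ord(\cV_s,x)\leq\ord(\cV,x)\qquad(x\in X).
\]
\item There are disjoint families $\cC_s\succ\cV$, $s\in S$, such that each
$x\in X$ is missed by $\cC_s$ for at most $\ord(\cV,x)$ indices $s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $(\varphi_V)_{V\in\cV}$ be a partition of unity subordinate to $\cV$. Assign
distinct numbers $w_{s,V}\in\{1,2,4,8,\ldots\}$ to the pairs
$(s,V)\in S\times\cV$, and put $\psi_{s,V}=e^{w_{s,V}}\varphi_V$. The open sets
\[
V^s=\Bigl\{x:\psi_{s,V}(x)>e^{-1/|S|}\max_{W\in\cV}\psi_{s,W}(x)\Bigr\}
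\subseteq V
\]
form a cover $\cV_s$, which we regard as indexed by $\cV$.

Fix $x$. Consider the bipartite graph on $S$ and $\{V\in\cV:x\in V\}$ in which
$s$ is joined to $V$ when $x\in V^s$. If $V$ and $W$ are both joined to $s$,
then
\[
|\log\psi_{s,V}(x)-\log\psi_{s,W}(x)|<1/|S|.
\]
Suppose that the graph has a cycle, and add these differences around it. The
terms $\log\varphi_V(x)$ cancel, so a signed sum of distinct powers of two has
absolute value less than $1$. This is impossible, since such a sum is a nonzero
integer. Hence the graph is a forest. It has $|S|+\ord(\cV,x)+1$ vertices and
$|S|+\sum_s\ord(\cV_s,x)$ edges, which proves (1).

For (2), let $\cC_s$ consist of the nonempty sets among
$X\setminus\bigcup_{W\neq V}W^s$, $V\in\cV$. These sets are closed and pairwise
disjoint, and they lie in members of $\cV$. The family $\cC_s$ misses $x$
exactly when $\ord(\cV_s,x)\geq1$.
\end{proof}

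\begin{Lemma}[see~\cite{Mey26}]\label{lem:join}
For open covers $\cV_1,\ldots,\cV_k$ of $X$ there is an open cover
$\cV\succ\cV_1\vee\cdots\vee\cV_k$ with
$\ord(\cV,x)\leq\sum_j\ord(\cV_j,x)$ for every $x\in X$.
\end{Lemma}

\begin{proof}
Subordinate partitions of unity define a map from $X$ to a product of $k$
simplices, which sends $x$ into a face of dimension at most
$\sum_j\ord(\cV_j,x)$. Triangulate the product without new vertices, and let
$\cV$ consist of the preimages of the open stars of the vertices. The preimage
of the star of $(V_1,\ldots,V_k)$ lies in $V_1\cap\cdots\cap V_k$, and a point
in a face of dimension $\ell$ lies in at most $\ell+1$ stars.
\end{proof}

We will need the next lemma for an action of a countably infinite amenable
group $G$. For a nonempty finite $F\subseteq G$ write
$\cU^F=\bigvee_{g\in F}g^{-1}\cU$. Then $\mdim(X,G,\cU)$ is the limit of
$\cD(\cU^F)/|F|$ as $F$ becomes more and more left
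invariant~\cite[Theorem~6.1]{LW00}. Dynamical dimension, the maps $I_f$ and
generators are defined as for $\Z$. When the action is understood we write
$\mdim(\cU)$ and $\Ddim(\cU)$.

\begin{Lemma}\label{lem:ddim}
Let $\cU$ be an open cover of $X$.
\begin{enumerate}
\item $\Ddim(\cU^F)\leq\Ddim(\cU)$ for every nonempty finite $F\subseteq G$.
\item If $\Ddim(\cU)<r$, there is an open cover $\cV\succ\cU$ such that, for
all sufficiently invariant $F$,
\[
\sum_{g\in F}\ord(\cV,gx)<r|F|\qquad(x\in X).
\]
\item $\mdim(\cU)\leq\Ddim(\cU)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Given $\cV\succ\cU$, split it into covers $\cV_g$, $g\in F$, by
Lemma~\ref{lem:split}(1), and apply Lemma~\ref{lem:join} to the covers
$g^{-1}\cV_g$. The result refines $\cU^F$, and its order at $x$ is at most
$\sum_g\ord(\cV_g,gx)$. The integral of this sum against an invariant measure
$\mu$ is at most $\int\ord(\cV,x)\,d\mu$.

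(2) Choose $\cV'\succ\cU$ with $\int\ord(\cV',x)\,d\mu<r$ for all invariant
$\mu$. Shrink it to an open cover $\cV$ whose members have closures in the
corresponding members of $\cV'$. The function
$\omega=\sum_{V\in\cV}1_{\overline V}-1$ is upper semicontinuous and lies
between $\ord(\cV,\cdot)$ and $\ord(\cV',\cdot)$. If the conclusion failed,
empirical measures along a F\o lner sequence would accumulate on an invariant
measure $\mu$ with $\int\omega\,d\mu\geq r$, a contradiction.

(3) If $\Ddim(\cU)<r$, then (2) and Lemma~\ref{lem:join} give
$\cD(\cU^F)<r|F|$ for all sufficiently invariant $F$.
\end{proof}

\subsection{The counting argument}

We return to a system $(X,T)$ and fix an integer $d\geq1$.

\begin{Proposition}\label{prop:count}
Let $\cW$ be an open cover with $\Ddim(\cW)<\theta d$. Then there are $N\geq1$
and disjoint families $\cE_{n,i}$, for $0\leq n<N$ and $1\leq i\leq d$, such
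that:
\begin{enumerate}
\item $\cE_{n,i}\succ\cW$;
\item $T^{n+1}\cE_{n+1,i}\succ T^n\cE_{n,i}$ whenever $n+1<N$;
\item each point of $X$ is missed by $\cE_{n,i}$ for fewer than $\theta dN$
pairs $(n,i)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:ddim}(2) there are $\cV\succ\cW$ and $N$ with
\begin{equation}\label{eq:birkhoff}
\sum_{t=0}^{N-1}\ord(\cV,T^tx)<\theta dN\qquad(x\in X).
\end{equation}
Apply Lemma~\ref{lem:split}(2) to $\cV$ to get disjoint families $\cC_{j,i}$,
for $0\leq j<N$ and $1\leq i\leq d$. Let $\cE_{n,i}$ consist of the nonempty
sets of the form
\[
E=\{x:T^{n-j}x\in C_j\text{ for all }0\leq j\leq n\},
\qquad C_j\in\cC_{j,i}.
\]
This is a disjoint family. We have $E\subseteq C_n$, which gives (1). We also
have $T^nE=\bigcap_{j=0}^nT^jC_j$, which gives (2).

Suppose that $\cE_{n,i}$ misses $x$. Then $\cC_{j,i}$ misses $T^tx$ for some
$j,t\geq0$ with $j+t=n$. The triple $(t,j,i)$ determines $(n,i)$. For each
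$0\leq t<N$, at most $\ord(\cV,T^tx)$ of the families $\cC_{j,i}$ miss $T^tx$.
So (3) follows from~\eqref{eq:birkhoff}.
\end{proof}

\begin{Definition}\label{def:good}
Let $\cU$ be an open cover and let $\theta>0$. A map
$f=(f_1,\ldots,f_d)\in C(X,K^d)$ is \emph{$(\cU,\theta)$-good} if there are
$N\geq1$, disjoint families $\cE_{n,i}$ for $0\leq n<N$ and $1\leq i\leq d$,
and sets $U_E\in\cU$ containing their members $E$, such that:
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item each point is missed by $\cE_{n,i}$ for fewer than $\theta dN$ pairs
$(n,i)$;
\item distinct members of $\cE_{n,i}$ have disjoint images under
$f_i\circ T^n$;
\item if $K=\Lambda$ and $E\in\cE_{n,i}$, then $E$ and $X\setminus U_E$ have
disjoint images under $f_i\circ T^n$.
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{prop:good}
Suppose that $\Ddim(\cW)<\theta d$ for every open cover $\cW$. Then, for every
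open cover $\cU$, the $(\cU,\theta)$-good maps form a dense open subset of
$C(X,K^d)$.
\end{Proposition}

\begin{proof}
For fixed families and sets $U_E$, conditions (G2) and (G3) are open in $f$. So
the set of good maps is open.

Let $f^0\in C(X,K^d)$ and $\eps>0$. Choose an open cover $\cW\succ\cU$ with
$\diam f^0_i(W)<\eps$ for all $W\in\cW$ and all $i$. Take the families of
Proposition~\ref{prop:count}, and for each of their members $E$ choose
$U_E\in\cU$ containing it. For each $i$, apply Lemma~\ref{lem:nested} to
$f^0_i$, the families $T^n\cE_{n,i}$, and the open sets
$T^nU_E\supseteq T^nE$. The resulting map $f$ is $(\cU,\theta)$-good, and each
$f_i$ is at distance less than $\eps$ from $f^0_i$.
\end{proof}

\subsection{Proof of the embedding criterion}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $\cU_k$ be open covers of $X$ with mesh tending to zero. By compactness,
the set of $f$ for which $I_f$ is $\cU_k$-compatible is open. The intersection
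of these sets is the set of generators, which is therefore a $G_\delta$.

\emph{Sufficiency.} Suppose that $\Ddim(\cU)<d$ for all $\cU$, and let $f$ be
$(\cU_k,1)$-good. By (G1), each $x\in X$ lies in a member $E$ of some
$\cE_{n,i}$. By (G3), every $y$ with $f_i(T^ny)=f_i(T^nx)$ lies in $U_E$. Hence
$I_f$ is $\cU_k$-compatible. Proposition~\ref{prop:good} and Baire's theorem
now show that the generators are dense.

\emph{Necessity.} Suppose that $\Ddim(\cU)\geq d$ for some $\cU$. We show that
the generators are not dense. We may assume that a generator
$f=(f_1,\ldots,f_d)$ exists. Since $I_f$ is an embedding, there are an open
cover $\cV$ of $\Lambda$ and $R\geq0$ such that $\cW=\bigvee_if_i^{-1}\cV$
satisfies $\cW_{-R}^R\succ\cU$. By Lemma~\ref{lem:ddim}(1),
$\Ddim(\cW)\geq d$.

As $\dim\Lambda=1$, Lemma~\ref{lem:split}(2) gives two disjoint families in
$\Lambda$ which refine $\cV$ and together cover $\Lambda$. Enlarge them to
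families $\cO_0,\cO_1\succ\cV$, each consisting of pairwise disjoint open sets.
Choose $\alpha\colon\Lambda\to[0,1]$ with
$\{\alpha<1\}\subseteq\bigcup\cO_0$ and $\{\alpha>0\}\subseteq\bigcup\cO_1$,
and put $\alpha_i=\alpha\circ f_i$.

We claim that if $\beta_1,\ldots,\beta_d\in C(X,\R)$ satisfy
\begin{equation}\label{eq:signs}
\beta_i<0\ \text{ on }\{\alpha_i=0\},
\qquad
\beta_i>0\ \text{ on }\{\alpha_i=1\},
\end{equation}
then all the $\beta_i$ vanish on some orbit. Indeed, for small $\eta>0$ the
sets
\[
\{\beta_i<\eta\}\cap f_i^{-1}O\quad(O\in\cO_0),
\qquad
\{\beta_i>-\eta\}\cap f_i^{-1}O\quad(O\in\cO_1)
\]
form an open cover refining $f_i^{-1}\cV$. Its order is at most $1$ on
$\{|\beta_i|<\eta\}$ and is $0$ elsewhere. By Lemma~\ref{lem:join},
\[
d\leq\Ddim(\cW)\leq\sup_\mu\sum_{i=1}^d\mu\{|\beta_i|\leq\eta\}.
\]
The supremum is attained, by upper semicontinuity. So the closed set
$\bigcap_i\{|\beta_i|\leq\eta\}$ contains the support of an invariant measure,
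and hence an orbit. Letting $\eta\to0$ proves the claim.

Let $\gamma\colon[0,1]\to\Lambda$ parametrize an arc, and let
$\pi\colon\Lambda\to[0,1]$ give the parameter of the nearest point of this arc.
The map $\pi$ is continuous, and it is locally constant off the arc. So it
takes only countably many values off the arc, and we can choose $q\in(0,1)$
with $\pi^{-1}(q)=\{\gamma(q)\}$. Define $f^0\in C(X,\Lambda^d)$ by
\[
f^0_i=\gamma\bigl(1-|2\alpha_i-1|\bigr).
\]
If $f'$ is close enough to $f^0$, then $u_i=\pi\circ f'_i-q$ is negative where
$\alpha_i\in\{0,1\}$ and positive where $\alpha_i=1/2$.

By Tietze's theorem there is a function $\beta_i$ which equals $u_i$ on
$\{\alpha_i\leq1/2\}$ and is positive on $\{\alpha_i\geq1/2\}$. These functions
satisfy~\eqref{eq:signs}. The claim gives $x\in X$ with $u_i(T^nx)=0$ and
$\alpha_i(T^nx)<1/2$ for all $n$ and $i$. Similarly, using functions which
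equal $-u_i$ on $\{\alpha_i\geq1/2\}$ and are negative on
$\{\alpha_i\leq1/2\}$, we get $y\in X$ with $u_i(T^ny)=0$ and
$\alpha_i(T^ny)>1/2$ for all $n$ and $i$. Then $x\neq y$, while every
coordinate of $I_{f'}(x)$ and of $I_{f'}(y)$ equals $\gamma(q)$. Hence no map
near $f^0$ is a generator.
\end{proof}

\section{Dynamical consequences}\label{sec:dynamical}

\subsection{Minimal systems}\label{sec:minimal}

Let a countably infinite amenable group $G$ act on $X$. A \emph{castle}
consists of finitely many open sets $B_j\subseteq X$ and nonempty finite
\emph{shapes} $S_j\subseteq G$ such that the \emph{levels} $sB_j$, $s\in S_j$,
are pairwise disjoint. Its \emph{remainder} is the closed set
$R=X\setminus\bigcup_jS_jB_j$.

\begin{Definition}[Niu~\cite{Niu22}]
The action has the \emph{uniform Rokhlin property} (URP) if for every $\eps>0$
there are castles with arbitrarily invariant shapes such that $\mu(R)<\eps$ for
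all invariant measures $\mu$.
\end{Definition}

Every infinite minimal $\Z$-system has the URP~\cite{Niu22}; this goes back
to~\cite[Lemma~3.3]{Lin99}. Meyerovitch~\cite[Theorem~9.2]{Mey26} showed that
mean dimension and dynamical dimension agree under the URP. We need this for
each cover separately.

\begin{Lemma}\label{lem:urp}
If the action has the URP, then $\Ddim(\cU)=\mdim(\cU)$ for every open cover
$\cU$.
\end{Lemma}

\begin{proof}
Put $m=\mdim(\cU)$ and let $\eps>0$. Choose a castle with
$\cD(\cU^{S_j})\leq(m+\eps)|S_j|$ for all $j$ and $\mu(R)<\eps$ for all
invariant $\mu$. The set of invariant measures is compact, so some open set
$R'\supseteq R$ also satisfies $\mu(R')<\eps$ for all of them. By
Lemma~\ref{lem:split}(1) there are open covers $\cW_{j,s}\succ\cU^{S_j}$,
$s\in S_j$, with
\[
\sum_{s\in S_j}\ord(\cW_{j,s},x)\leq(m+\eps)|S_j|\qquad(x\in X).
\]
The sets $s(B_j\cap W)$, $W\in\cW_{j,s}$, together with the sets $R'\cap U$,
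$U\in\cU$, form an open cover $\cV\succ\cU$. For every invariant $\mu$,
\begin{align*}
\int\ord(\cV,x)\,d\mu
&\leq\sum_j\int_{B_j}\sum_{s\in S_j}\ord(\cW_{j,s},x)\,d\mu+|\cU|\,\mu(R')\\
&\leq m+\eps+|\cU|\eps.
\end{align*}
Hence $\Ddim(\cU)\leq m$. The reverse inequality is Lemma~\ref{lem:ddim}(3).
\end{proof}

The strict inequality in Theorem~\ref{thm:main}(1) comes from minimality.

\begin{Lemma}\label{lem:strict}
Suppose that the action is minimal. Let $Y$ be a compact metrizable space with
$\dim Y\leq d$, where $d\geq1$, and let $f\in C(X,Y)$. If $I_f$ is
$\cU$-compatible, then $\mdim(\cU)<d$.
\end{Lemma}

\begin{proof}
The sets $Y^G\setminus I_f(X\setminus U)$, $U\in\cU$, form an open cover of
$Y^G$. Hence there are a finite set $F\subseteq G$ and an open cover $\cV$ of
$Y$, of order at most $d$ at every point, such that $\cW=f^{-1}\cV$ satisfies
$\cW^F\succ\cU$. Choose a nonempty open set $B$ whose closure lies in one
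member of $\cW$, and remove $\overline B$ from all the other members. The new
cover has order $0$ on $B$ and at most $d$ elsewhere. By minimality $X$ is
covered by $k$ translates of $B$ for some $k$, so $\mu(B)\geq1/k$ for every
invariant $\mu$. By Lemma~\ref{lem:ddim},
\[
\mdim(\cU)\leq\Ddim(\cW^F)\leq\Ddim(\cW)\leq d(1-1/k).\qedhere
\]
\end{proof}

For condition~(4) we keep track of the additive constants in two known
arguments: the compression argument of Lindenstrauss and Weiss, and the
construction of metrics by Baire category
in~\cite{Lin99,LT19,GPW26}. We use the former in the following form, where
$\pi_J$ denotes the projection to the coordinates in $J$.

\begin{Lemma}[{\cite[proof of Theorem~4.2]{LW00}; see~\cite[Lemma~3.4]{Bar26}}]
\label{lem:compression}
Let $I$ be a finite set, let $Z\subseteq[0,1]^I$ be nonempty and compact, and
let $1\leq k\leq|I|$. Suppose that some $q\in(0,1)^I$ satisfies
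$\pi_J(q)\notin\pi_J(Z)$ for all $J\subseteq I$ with $|J|=k$. Then some map
from $Z$ to the $(k-1)$-skeleton of $[0,1]^I$ leaves unchanged all coordinates
equal to $0$ or~$1$.
\end{Lemma}

\begin{Proposition}\label{prop:entropy}
Let $(X,T)$ be a system, let $r>0$, and consider the condition
\begin{equation}\label{eq:entropy}
\liminf_{\eps\to0}\bigl(S(X,T,\rho,\eps)-r\log(1/\eps)\bigr)=-\infty.
\end{equation}
\begin{enumerate}
\item If some compatible metric $\rho$ satisfies~\eqref{eq:entropy}, then
$\mdim(\cU)<r$ for every open cover $\cU$.
\item If $\Ddim(\cU)<r$ for every open cover $\cU$, then some compatible metric
$\rho$ satisfies~\eqref{eq:entropy}.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Let $m=|\cU|$. Since $\mdim(\cU)\leq m-1$, we may assume $r<m$. Choose
$L\geq1$ and $L$-Lipschitz functions $\psi_U\colon X\to[0,1]$, $U\in\cU$, such
that $\psi_U$ vanishes off $U$ and $\max_U\psi_U=1$ everywhere.
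By~\eqref{eq:entropy} there are $\eps<1/L$ and $0<r'<r$ with
\begin{equation}\label{eq:margin}
m\log2+S(X,T,\rho,\eps)+r'\log(L\eps)<0.
\end{equation}
Define $\Psi\colon X\to[0,1]^{mn}$ by
$\Psi(x)=(\psi_U(T^tx))_{0\leq t<n,\,U\in\cU}$, and let $k=\lceil r'n\rceil$.
For $|J|=k$, the set $\pi_J\Psi(X)$ is covered by $\#(\rho_n,\eps)$ cubes of
side $L\eps$. So the points $q$ with $\pi_J(q)\in\pi_J\Psi(X)$ for some such
$J$ form a set of volume at most
\[
2^{mn}\,\#(\rho_n,\eps)\,(L\eps)^k.
\]
By~\eqref{eq:margin} this is less than $1$ for large $n$. Composing $\Psi$ with
the map of Lemma~\ref{lem:compression} gives a map $\Psi'$ from $X$ to a
polyhedron of dimension $k-1$. For each $x$ and $t$, some coordinate $(t,U)$ of
$\Psi'(x)$ equals $1$, and the coordinate $(t,U)$ vanishes off $T^{-t}U$. So
$\Psi'$ is $\cU_0^{n-1}$-compatible, and $\cD(\cU_0^{n-1})\leq k-1$
by~\cite[Proposition~2.4]{LW00}. Hence $\mdim(\cU)\leq r'$.

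(2) For $\Phi\in C(X,\ell^2)$ let $\rho^\Phi(x,y)=\|\Phi(x)-\Phi(y)\|$. Let
$\mathcal G_k$ be the set of $\Phi$ such that
\[
\#(\rho^\Phi_n,\eps)<(e^{-k}\eps^{-r})^n
\quad\text{for some }n\geq1\text{ and some }0<\eps<1/k.
\]
This set is open. To see that it is dense, fix $\Phi_0$ and an open cover $\cU$
whose members have small images under $\Phi_0$. By Lemma~\ref{lem:ddim}(2)
there are $r'<r$, $\cV\succ\cU$ and $n$ with
$\sum_{t=0}^{n-1}\ord(\cV,T^tx)<r'n$ for all $x$. Put
$\Phi=\sum_V\varphi_Vu_V$, where $(\varphi_V)$ is a partition of unity
subordinate to $\cV$ and $u_V\in\Phi_0(V)$. Then $\Phi$ is close to $\Phi_0$.
The points $(\Phi(T^tx))_{0\leq t<n}$ lie in finitely many polytopes of
dimension at most $r'n$. Thus $\#(\rho^\Phi_n,\eps)=O(\eps^{-r'n})$ as
$\eps\to0$, and $\Phi\in\mathcal G_k$.

The injective maps form a dense $G_\delta$ subset of $C(X,\ell^2)$, so some
injective $\Phi$ lies in every $\mathcal G_k$. The metric $\rho^\Phi$
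satisfies~\eqref{eq:entropy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\Ddim(\cU)=\mdim(\cU)$ for every $\cU$. This follows from
Lemma~\ref{lem:urp} if $X$ is infinite, and both sides vanish if $X$ is finite.
So (1)$\Rightarrow$(3) follows from Theorem~\ref{thm:all}, and
(1)$\Leftrightarrow$(4) from Proposition~\ref{prop:entropy}. The implication
(3)$\Rightarrow$(2) holds because $\dim\Lambda^d\leq d$, and
(2)$\Rightarrow$(1) is Lemma~\ref{lem:strict}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gen}]
Since $\dim X>0$, we have $\gen(X,T)\geq1$. By Theorem~\ref{thm:main},
$\gen(X,T)$ is then the least integer which exceeds $\mdim(\cU)$ for every
$\cU$. This gives the first two assertions.

If $\mu$ is $T^k$-invariant, then $\bar\mu=\frac1k\sum_{j=0}^{k-1}T^j_*\mu$ is
$T$-invariant and $\mu\leq k\bar\mu$. Hence
$\Ddim(X,T^k)\leq k\Ddim(X,T)=km$, and Theorem~\ref{thm:all} gives
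$\gen(X,T^k)\leq km+1$. On the other hand,
$\gen(X,T^k)\geq\mdim(X,T^k)=km$ by~\cite{LW00}.
\end{proof}

\subsection{Amenable actions}\label{sec:amenable}

Proposition~\ref{prop:count} uses the order of $\Z$. For other groups we use
castles in its place. An action has \emph{comparison} if the following holds
whenever $R$ is closed, $O$ is open, and $\mu(R)<\mu(O)$ for all invariant
$\mu$: there are finitely many open sets $O_l$ covering $R$, and elements
$g_l\in G$, such that the sets $g_lO_l$ are pairwise disjoint subsets of $O$.

Free actions of countably infinite abelian groups with the marker property, and
in particular free minimal ones, have the URP and
comparison~\cite[Corollary~E]{Nar24}. Using comparison to dispose of the
remainder of a castle is also the approach of~\cite{Nar24,GuL26} to cubical
shifts.

\begin{Proposition}\label{prop:translates}
Let a countably infinite amenable group $G$ act on $X$ with the URP and
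comparison, and let $\cU$ be an open cover with $\mdim(\cU)<d$. Then there are
disjoint families $\cE_1,\ldots,\cE_d\succ\cU$ and a finite cover
$\cC\succ\cU$ of $X$ which consists of translates of members of these families.
\end{Proposition}

\begin{proof}
Let $m=|\cU|$, and choose $0<\eps<1$ with $\mdim(\cU)+(m+1)\eps<d$. Take a
castle such that $\mu(R)<\eps/4$ for all invariant $\mu$, and
\[
\cD(\cU^{S_j})\leq(\mdim(\cU)+\eps)|S_j|,
\qquad
|S_j|\geq2/\eps
\]
for all $j$. Choose $S'_j\subseteq S_j$ with $|S'_j|=\lfloor\eps|S_j|\rfloor$.
The set $\bigcup_jS'_jB_j$ has measure greater than $\eps/4$ for every
invariant measure. By comparison, $R$ is covered by open sets $O_l$ with
pairwise disjoint translates $g_lO_l\subseteq\bigcup_jS'_jB_j$.

Shrink the open cover formed by the levels and the sets $O_l$ to a compact
cover. This gives compact sets $B_j^*\subseteq B_j$ and $O_l^*\subseteq O_l$
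such that the sets $sB_j^*$, $s\in S_j$, and $O_l^*$ cover $X$. Each $g_lO_l^*$
meets each level in a compact set, so after enlarging the $B_j^*$ we may assume
that $g_lO_l^*\subseteq\bigcup_jS'_jB_j^*$.

Let $\cZ$ be the open cover formed by $X\setminus\bigcup_lg_lO_l^*$ and the
sets $g_l(O_l\cap U)$, $U\in\cU$. Its order is at most $m$ at every point. A
member of $\cZ$ which meets $g_lO_l^*$ lies in $g_lU$ for some $U\in\cU$. By
subadditivity of $\cD$, the cover $\cW_j=\cU^{S_j}\vee\cZ^{S'_j}$ satisfies
\[
\cD(\cW_j)\leq(\mdim(\cU)+\eps)|S_j|+m\eps|S_j|<d|S_j|.
\]
By Lemma~\ref{lem:split}(2) there are disjoint families
$\cC_{j,s,i}\succ\cW_j$, for $s\in S_j$ and $1\leq i\leq d$, which for each $j$
together cover $X$. Let $\cE_i$ consist of the nonempty sets
\[
s(C\cap B_j^*),\qquad C\in\cC_{j,s,i},
\]
over all $j$ and $s\in S_j$. It is a disjoint family because the levels are
disjoint, and it refines $\cU$ because $\cW_j\succ s^{-1}\cU$.

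Let $x\in X$. Suppose first that $x=tb$ with $t\in S_j$ and $b\in B_j^*$.
Choose $s$, $i$ and $C\in\cC_{j,s,i}$ with $b\in C$, and put
$E=s(C\cap B_j^*)\in\cE_i$. Then $x\in ts^{-1}E\subseteq tC$, and $tC$ lies in
a member of $\cU$.

Otherwise $x\in O_l^*$ for some $l$, and $g_lx=tb$ with $t\in S'_j$ and
$b\in B_j^*$. Choose $s$, $i$, $C$ and $E$ as before. The set $tC$ lies in a
member of $\cZ$ and meets $g_lO_l^*$, so $tC\subseteq g_lU$ for some $U\in\cU$.
Hence $x\in g_l^{-1}ts^{-1}E\subseteq U$. Only finitely many translates arise
in the two cases, and they form the cover $\cC$.
\end{proof}

\begin{Theorem}\label{thm:amenable}
Let a countably infinite amenable group $G$ act on $X$ with the URP and
comparison, and let $d\geq1$.
\begin{enumerate}
\item If $\mdim(X,G,\cU)<d$, then for some $a$ there is $f\in C(X,H_a^d)$ such
that $I_f$ is $\cU$-compatible.
\item If $\mdim(X,G,\cU)<d$ for every open cover $\cU$, then the generators
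form a dense $G_\delta$ subset of $C(X,\Lambda^d)$.
\end{enumerate}
If the action is also minimal, then conditions \textup{(1)}, \textup{(2)} and
\textup{(3)} of Theorem~\ref{thm:main} are equivalent for $(X,G)$.
\end{Theorem}

\begin{proof}
Take $\cE_1,\ldots,\cE_d$ and $\cC$ from Proposition~\ref{prop:translates}. For
each $E\in\cE_i$ choose an open set $O_E\supseteq E$ such that, for each of the
finitely many translates $hE$ listed in $\cC$, the set $hO_E$ lies in a member
of $\cU$. Suppose that $f=(f_1,\ldots,f_d)$ satisfies
\begin{equation}\label{eq:separate}
f_i(E)\cap f_i(X\setminus O_E)=\varnothing
\qquad(E\in\cE_i,\ 1\leq i\leq d).
\end{equation}
If $x\in hE$ and $I_f(y)=I_f(x)$, then $f_i(h^{-1}y)\in f_i(E)$, so
$y\in hO_E$. Hence $I_f$ is $\cU$-compatible.

For (1), assign a separate spoke to each $E\in\cE_i$. Choose functions
$\lambda_E\colon X\to[0,1]$, equal to $1$ on $E$, with pairwise disjoint
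supports contained in the sets $O_E$. Let $f_i(x)$ be the point at height
$\lambda_E(x)$ on the spoke of $E$ if $\lambda_E(x)>0$, and the hub if all the
$\lambda_E(x)$ vanish. Then~\eqref{eq:separate} holds.

For (2), let $f^0\in C(X,\Lambda^d)$, let $\eps>0$, and let $\cU$ be so fine
that $\diam f^0_i(U)<\eps$ for all $U\in\cU$ and all $i$.
Lemma~\ref{lem:one-level} gives maps $f_i$, at distance less than $\eps$ from
$f^0_i$, which satisfy~\eqref{eq:separate}. So for every open cover the maps
$f$ with $I_f$ compatible are dense, and we conclude by Baire's theorem as in
the proof of Theorem~\ref{thm:all}.

The last assertion follows from (2) and Lemma~\ref{lem:strict}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spoke}]
If $X$ is finite, both conditions hold. If $X$ is infinite, the action of $\Z$
is free and minimal, so it has the URP and comparison. Apply
Theorem~\ref{thm:amenable}(1) and Lemma~\ref{lem:strict}.
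\end{proof}

\section{Further consequences}\label{sec:further}

For Theorem~\ref{thm:all} we needed only one family $\cE_{n,i}$ containing a
given point. A definite proportion of them gives the superposition theorem, by
Kolmogorov's iteration.

\begin{proof}[Proof of Theorem~\ref{thm:superposition}]
Let $\cU_k$ be open covers with mesh tending to zero. By
Proposition~\ref{prop:good}, a generic $f\in C(X,K^d)$ is
$(\cU_k,\delta/d+1/k)$-good for every $k$. Fix such an $f$, and let
$A>d/(d-c\delta)$. Choose $\theta>\delta/d$ and $\eps>0$ with
$1-c\theta-\eps\geq1/A$, and put
\[
a=1-\frac{c\theta}{2},\qquad b=\frac{c\theta}{2}+\eps.
\]
Then $a-b\geq1/A$.

We claim that if $\|\phi\|_\infty\leq1$, there are $N$ and functions
$h_{n,i}\in C(K,\R)$ with $\|h_{n,i}\|_\infty\leq1$ such that
\begin{equation}\label{eq:step}
\Bigl\|\frac1{dN}\sum_{n=0}^{N-1}\sum_{i=1}^dh_{n,i}\circ f_i\circ T^n
-a\phi\Bigr\|_\infty\leq b.
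\end{equation}
Take $k$ so large that $\delta/d+1/k\leq\theta$ and $\phi$ varies by at most
$\eps$ on each member of $\cU_k$. Let $N$, $\cE_{n,i}$ and $U_E$ be as in
Definition~\ref{def:good}. Fix $(n,i)$. By (G2) there are functions
$\lambda_E\colon K\to[0,1]$, $E\in\cE_{n,i}$, with pairwise disjoint supports
and with $\lambda_E=1$ on $f_i(T^nE)$. If $K=\Lambda$, then by (G3) we may also
take $\lambda_E=0$ on $f_i(T^n(X\setminus U_E))$. Pick $x_E\in E$ and put
\[
h_{n,i}=\sum_{E\in\cE_{n,i}}\phi(x_E)\lambda_E.
\]

Fix $x$, and write $v_{n,i}=h_{n,i}(f_i(T^nx))$. If $\cE_{n,i}$ does not miss
$x$, then
\begin{equation}\label{eq:good-term}
|v_{n,i}-\phi(x)|\leq\eps.
\end{equation}
For all $(n,i)$ we have
\begin{equation}\label{eq:any-term}
\Bigl|v_{n,i}-\Bigl(1-\frac c2\Bigr)\phi(x)\Bigr|\leq\frac c2+\eps.
\end{equation}
For $K=[0,1]$ this follows from $|v_{n,i}|\leq1$. For $K=\Lambda$, the value
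$v_{n,i}$ is either $0$ or of the form $\lambda\phi(x_E)$ with
$0<\lambda\leq1$ and $x\in U_E$. So it is within $\eps$ of $\lambda\phi(x)$ for
some $\lambda\in[0,1]$, which gives~\eqref{eq:any-term}.

By (G1), the terms satisfying~\eqref{eq:good-term} have total weight at least
$1-\theta$ in the average of the $v_{n,i}$. Use~\eqref{eq:good-term} on a part
of weight exactly $1-\theta$, and~\eqref{eq:any-term} on the rest. This
gives~\eqref{eq:step}.

By scaling, from any $\phi$ we can subtract a finite sum
$\sum g_{n,i}\circ f_i\circ T^n$ with
$\sum\|g_{n,i}\|_\infty\leq\|\phi\|_\infty/a$, leaving a remainder of norm at
most $(b/a)\|\phi\|_\infty$. Repeat this with the remainder, and collect the
terms with the same $(n,i)$. The sum of their norms is at most
\[
\frac1a\sum_{j=0}^\infty\Bigl(\frac ba\Bigr)^j\|\phi\|_\infty
=\frac{\|\phi\|_\infty}{a-b}\leq A\|\phi\|_\infty.\qedhere
\]
\end{proof}

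A map with the property in Theorem~\ref{thm:superposition} is a generator. So
the thresholds $d$ and $d/2$ cannot be increased, by~\cite{LW00}
and~\cite{LT14} respectively. For embeddings in cubical shifts we can also
treat the critical value when no cover attains it.

\begin{Corollary}\label{cor:cubes}
If $\Ddim(X,T,\cU)<d/2$ for every open cover $\cU$, then the generators form a
dense $G_\delta$ subset of $C(X,[0,1]^d)$.
\end{Corollary}

\begin{proof}
Let $f$ be $(\cU,1/2)$-good, and suppose that $I_f(x)=I_f(y)$. By (G1), some
$\cE_{n,i}$ misses neither $x$ nor $y$. By (G2) the two points lie in the same
member of $\cE_{n,i}$, and hence in a common member of $\cU$. Now apply
Proposition~\ref{prop:good} and Baire's theorem.
\end{proof}

\begin{Remark}\label{rem:critical}
Both cases of Corollary~\ref{cor:gen} occur for $m=1$. Jin and Qiao~\cite{JQ21}
constructed a minimal subsystem of $[0,1]^\Z$ of mean dimension $1$. By
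Theorem~\ref{thm:main}, each of its open covers has mean dimension less than
$1$. Lindenstrauss and Tsukamoto~\cite{LT14} constructed a minimal system of
mean dimension $1$ which does not embed in $([0,1]^2)^\Z$. Since $\Lambda$ is
planar, this system does not embed in $\Lambda^\Z$, so one of its open covers
has mean dimension exactly $1$.
\end{Remark}

\begin{Remark}
No $d$-dimensional compact polyhedron $P$ can replace $\Lambda^d$ in
Theorem~\ref{thm:all}. Let $M$ be the $d$-dimensional Menger compactum, and let
$T$ exchange the two halves of $X=M\times\{0,1\}$. Splitting a cover of $M$
between the two halves by Lemma~\ref{lem:split}(1) shows that
$\Ddim(X,T)\leq d/2$. A generator with values in $P$ would embed $M$ in $P^2$.
By Baire's theorem, some nonempty open subset of $M$ would then embed in a
simplex of dimension at most $2d$. But every such subset contains a copy of the
$d$-skeleton of the $(2d+2)$-simplex, which does not embed in $\R^{2d}$ by the
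van Kampen-Flores theorem.
\end{Remark}

\end{document}
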